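\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\dcl}{\operatorname{dcl}}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A Sum-product Gap Via Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative sum-product theorem for fields with a continuous real dimension $\delta$. If the sumset and the product set of a type-definable set $X$ both have dimension less than $\frac87\delta(X)$, then, up to a set of smaller dimension, $X$ lies in a dilate of a definable subfield of finite dimension. He and Starchenko had treated the case of no expansion at all. For finite sets we obtain the exponent $8/7-\epsilon$ in every field, in place of $12/11$, with optimal bounds on the subfield and on the exceptional set. The main tool is a fibring inequality, which also gives a projection theorem with the optimal constant $1/3$.
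\end{abstract}

\maketitle

\section{Introduction}

For subsets $A,B$ of a field, put
\[A+B=\{a+b:a\in A,\ b\in B\},\qquad AB=\{ab:a\in A,\ b\in B\}.\]
Erd\H{o}s and Szemer\'edi \cite{ES} proved that $\max\{|A+A|,|AA|\}\gg |A|^{1+c}$ for finite sets of integers, with an absolute constant $c>0$. In positive characteristic finite subfields are counterexamples, and by the work of Bourgain, Katz and Tao \cite{BKT} (see also \cite{Tao}) they are essentially the only ones. To our knowledge, the best exponent established for all finite fields is that of Li and Roche-Newton.

\begin{theorem}[\cite{LRN}]\label{lrn}
Suppose that $A\subseteq\F_q^\times$ satisfies $|A\cap cG|\leq |G|^{1/2}$ for every subfield $G$ and every $c\in\F_q$. Then
\[\max\{|A+A|,|AA|\}\gg |A|^{12/11}(\log|A|)^{-5/11}.\]
\end{theorem}

More is known for special sets. Lewko \cite{Lewko} obtains the exponent $49/38-\epsilon$ in characteristic $p$ when $|A|\leq p^{1/3}$. Cochrane, Cochrane and Spencer \cite{CCS} obtain $3/2$ for multiplicative subgroups of size less than $q^{2/3}$ that generate $\F_q$. Neither result applies to a general subset of $\F_{2^n}$. See also \cite{KM} for arbitrary rings, and \cite{BSSZ} for the failure of the exponent $2-\epsilon$ over the reals.

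He and Starchenko replaced cardinality by an abstract dimension. Below, $F$ is a sufficiently saturated expansion of a field with a continuous real dimension $\delta$ in their sense.

\begin{theorem}[\cite{HS}]\label{hs}
Let $X\subseteq F$ be type-definable over $A$, with $0<\delta(X)=\delta(X+X)=\delta(XX)<\infty$. For every generic type $p$ on $X$ over $A$, the set $\frac{p-p}{p-p}$ is a definable subfield of dimension $\delta(X)$.
\end{theorem}

We show that the subfield persists when the dimension grows by a fixed proportion, and that it accounts for almost all of $X$.

\begin{theorem*}[Theorem~\ref{main}]
Let $X\subseteq F$ be type-definable over $A$, with $0<\delta(X)<\infty$. Suppose that
\begin{gather*}
\delta(X+X)\leq(1+\alpha)\delta(X),\qquad \delta(XX)\leq(1+\beta)\delta(X),\\
5\alpha+\beta+\max\{\alpha,\beta\}<1.
\end{gather*}
Let $p$ be a generic type on $X$ over $A$, and let $c\models p$. Then the subfield $K$ generated by $p/p$ is definable and has finite dimension, and
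\[\delta(X\setminus cK)\leq(\alpha+\beta)\delta(X).\]
If $6\alpha+2\beta<1$, then $\delta(K)\leq\frac{1+\beta}{1-6\alpha-2\beta}\,\delta(X)$. If $12\alpha+5\beta<1$, or if $\delta$ is a coarse pseudo-finite dimension, then $K=\frac{p-p}{p-p}$.
\end{theorem*}

The hypothesis holds for $\alpha=\beta<1/7$, and the case $\alpha=\beta=0$ contains Theorem~\ref{hs}. The explicit bound on $\delta(K)$ comes from a projection theorem.

\begin{theorem*}[Theorem~\ref{projection}]
Let $Y\subseteq F$ be type-definable over $A$, with $0<\delta(Y)<\infty$, and let $\xi\in F$ have finite dimension over $A$. If
\[\delta(Y+\xi Y)<\delta(Y)+\min\left\{\delta(Y),\ \tfrac13\delta(\xi/A)\right\},\]
then $\xi$ lies in a dilate of a subfield of finite dimension, both being definable over parameters independent from $\xi$.
\end{theorem*}

The constant $1/3$ is optimal. This theorem also extends the second theorem of \cite{HS}, which assumes $\delta(YY-Y)=\delta(Y)$, to the range $\delta(YY-Y)<\frac43\delta(Y)$ (Corollary~\ref{yyy}). Its finite form is Corollary~\ref{finiteprojection}; earlier estimates for sums of dilates in arbitrary finite fields can be found in \cite{BG,MP}.

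Applied to the coarse pseudo-finite dimension, Theorem~\ref{main} gives an inverse theorem that is uniform over all fields.

\begin{corollary*}[Corollary~\ref{maincor}]
For every $\epsilon>0$ there is $N$ such that the following holds. If $A$ is a finite subset of a field, $|A|\geq N$, and
\[|A+A|^5\,|AA|\,\max\{|A+A|,|AA|\}\leq|A|^{8-\epsilon},\]
then there are a finite subfield $K$ and an element $c\neq0$ with
\[|K|\leq 2\,\frac{|A+A||AA|}{|A|},\qquad |A\setminus cK|\leq 2\,\frac{|A+A||AA|}{|A|^2}.\]
\end{corollary*}

In particular, if $A$ is large and no dilate of a subfield of size at most $2|A|^{9/7}$ contains half of $A$, then $\max\{|A+A|,|AA|\}\geq|A|^{8/7-\epsilon}$. This improves both the exponent and the hypothesis of Theorem~\ref{lrn}.

The exponent $8$ in the corollary cannot be increased, and both conclusions are optimal up to constant factors (Example~\ref{sharp}). Likewise, for $\alpha=0$ the range $\beta<1/2$ in Theorem~\ref{main} is optimal. We do not determine the optimal threshold when $\alpha=\beta$: we show only that $1/7$ cannot be replaced by anything larger than $1/2$.

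Both proofs rest on Lemma~\ref{fibring}, a dimensional form of the fibring inequality of Gowers, Green, Manners and Tao \cite{GGMT}. We use it as submodularity is used in Hamidoune's isoperimetric method \cite{Ham}, and in the proof of Kneser's theorem for field extensions by Bachoc, Serra and Z\'emor \cite{BSZ}. The lemma splits two sets with small projections into a sum and a fibre, without increasing their total ``defect''. A fibre whose dimension lies in a certain window has large defect, so that the sum has smaller defect than before. As defects are non-negative, this cannot go on forever, and the obstruction turns out to be a subfield.

\section{Continuous Real Dimension}

We use the dimensions of \cite[Section 2]{HS}. Such a function $\delta$ assigns a value in $[0,\infty]$ to each definable set. It vanishes on finite sets, turns finite unions into maxima and Cartesian products into sums, satisfies the usual fibre inequalities for definable surjections, and is continuous in parameters. The dimension of a type-definable set is the infimum of the dimensions of its definable supersets, and $\delta(a/B)$ is the dimension of $\tp(a/B)$. We need the following standard properties; see \cite[Section 2]{HS} and \cite[2.10]{Hru}.

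\begin{proposition}\label{basic}
In a sufficiently saturated model the following hold.
\begin{enumerate}
\item The value $\delta(a/B)$ is invariant under automorphisms, does not increase when $B$ is enlarged, and is $0$ if $a\in\dcl(B)$. For an increasing chain, $\delta(a/\bigcup_nB_n)=\inf_n\delta(a/B_n)$.
\item (additivity) $\delta(a,b/B)=\delta(a/Bb)+\delta(b/B)$.
\item (existence) If $Z\neq\emptyset$ is type-definable over $B$, then $\delta(Z)$ is the maximum of $\delta(a/B)$ over $a\in Z$.
\end{enumerate}
\end{proposition}

\begin{definition}
An element attaining the maximum in (3) is \emph{generic} in $Z$ over $B$. Now let all tuples have finite dimension over $B$. We write $a\ind_BC$ if $\delta(a/BC)=\delta(a/B)$. The tuples $a_1,\dots,a_n$ are \emph{independent} over $B$ if $\delta(a_1,\dots,a_n/B)=\sum_i\delta(a_i/B)$. A \emph{generic copy} of $a$ over $B$ is a tuple $a'\equiv_Ba$ with $a'\ind_Ba$.
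\end{definition}

By additivity, $\ind$ is symmetric on tuples of finite dimension, and definable functions of disjoint parts of an independent family are independent. By existence, given $a$, $B$ and $C$, there is $a'\equiv_Ba$ with $a'\ind_BC$.

\begin{lemma}\label{calculus}
Let all tuples have finite dimension over $B$.
\begin{enumerate}
\item If $v\ind_BC$ and $u,u'\in\dcl(Bv)$, then $\delta(u/BCu')=\delta(u/Bu')$.
\item If $u\in\dcl(Bv)\cap\dcl(Bv')$ and $z\in\dcl(Bvv')$, then
\[\delta(u/B)\leq\delta(v'/B)-\delta(z/Bv).\]
\item If $a,b,c$ are independent elements of a definable abelian group, then
\[\delta(a+b+c/B)\leq\delta(a+b/B)+\delta(a+c/B)-\delta(a/B).\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\delta(v/B)=\delta(u'/B)+\delta(u/Bu')+\delta(v/Buu')$. Adding $C$ to the parameters preserves the sum and increases no term.

(2) We have
\[\delta(v'/B)-\delta(u/B)=\delta(v'/Bu)\geq\delta(v'/Bv)\geq\delta(z/Bv).\]

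(3) This is the inequality of Kaimanovich and Vershik \cite{KV}. Apply (2) with $u=a+b+c$, $v=(a+b,c)$, $v'=(a+c,b)$ and $z=b$, noting that $\delta(b/Bv)=\delta(a/B)+\delta(b/B)-\delta(a+b/B)$.
\end{proof}

Two independent realizations of a type need not have a unique joint type. The next lemma is our substitute for independent copies of random variables.

\begin{lemma}\label{array}
Let $a_0,b_0,c_0$ be independent over $B$, and let $n\geq1$. They extend to an independent family $a_i,b_j,c_l$ $(0\leq i,j,l\leq n)$ with $(a_i,b_j,c_l)\equiv_B(a_0,b_0,c_0)$ for all $i,j,l$.
\end{lemma}

\begin{proof}
Choose $a_1,\dots,a_n$ realizing $\tp(a_0/Bb_0c_0)$, then $b_1,\dots,b_n$ realizing $\tp(b_0/Ba_0\dots a_nc_0)$, and then $c_1,\dots,c_n$ realizing the type of $c_0$ over $B$ and all the $a_i,b_j$. Take each realization generic over everything chosen before. These types have dimensions $\delta(a_0/B)$, $\delta(b_0/B)$ and $\delta(c_0/B)$, so the family stays independent.
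\end{proof}

\begin{example}[\cite{Hru}]\label{pf}
On an ultraproduct of fields $F_n$, a sequence $N_n\to\infty$ gives a function
\[\delta\Bigl(\prod_{n\to\mathcal U}Z_n\Bigr)=\lim_{n\to\mathcal U}\frac{\log|Z_n|}{\log N_n}\]
on internal sets. Every countable language of internal sets extends to a countable one in which $\delta$ is a continuous dimension; see also \cite{BB}. We call this dimension, and its extension to elementary extensions, a \emph{coarse pseudo-finite dimension}. The ultraproduct is $\aleph_1$-saturated. So in statements about finitely many definable sets, we may assume that their parameters lie in the ultraproduct.
\end{example}

\section{Conventions}

From now on $F$ is a sufficiently saturated and homogeneous expansion of a field, with a dimension $\delta$. Tuples are finite, and parameter sets $A,B,C$ are small. Behind the slash in $\delta(\,\cdot\,/\,\cdot\,)$, and in $\tp$, $\dcl$, $\ind$ and $\equiv$, juxtaposition means union. A type is identified with its set of realizations. Algebraic operations on sets are taken elementwise, with zero denominators omitted. A \emph{dilate} of a subfield $K$ is a set $cK$ with $c\neq0$.

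If $K'\subsetneq K$ are definable subfields, then $2\delta(K')\leq\delta(K)$. Indeed, for $t\in K\setminus K'$ the map $(z,z')\mapsto z+tz'$ embeds $K'\times K'$ in $K$.

\section{Linear Projections}

\begin{definition}
A \emph{configuration} over $B$ is a triple $(x,y,\xi)$ of elements of $F$ of finite dimension, independent over $B$, with $\xi\neq0$. We attach to it the numbers
\[T=\delta(x/B)+\delta(y/B),\qquad s=\delta(\xi/B),\qquad u=\delta(x+\xi y/B\xi),\]
and the \emph{defect} $\Phi=2u-T$. We write $\psi(t)=\min\{t,2s-t\}$.
\end{definition}

Adding $y$ or $x$ to the parameters shows that $u\geq\delta(x/B)$ and $u\geq\delta(y/B)$. Hence $\Phi$ is the sum of the two non-negative numbers $u-\delta(x/B)$ and $u-\delta(y/B)$. In particular $\Phi\geq|\delta(x/B)-\delta(y/B)|\geq0$.

\subsection{Kaufman and Falconer Estimates}

The next two lemmas are analogues of the projection estimates in \cite{Kau} and \cite{Fal}.

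\begin{lemma}\label{kaufman}
Every configuration satisfies $u\geq\min\{T,s\}$, and hence $\Phi\geq\psi(T)$.
\end{lemma}

\begin{proof}
Put $v=x+\xi y$, and let $(x',y')$ be a generic copy of $(x,y)$ over $B\xi v$. Then $\delta(x',y'/B\xi xy)=T-u$, so
\begin{equation}\label{collision}
\delta(\xi,x,y,x',y'/B)=s+2T-u,\qquad x+\xi y=x'+\xi y'.
\end{equation}
If $u<T$, then $(x',y')\neq(x,y)$, and so $\xi=(x-x')/(y'-y)$. The dimension in \eqref{collision} is then at most $2T$, which gives $s\leq u$.
\end{proof}

\begin{lemma}\label{falconer}
Assume that $\delta$ is a coarse pseudo-finite dimension. Let $(x,y,\xi)$ be a configuration over $B$, with $\xi$ in a $B$-definable dilate $D$ of a definable subfield $K$ of dimension $k<\infty$. Then $u\geq\min\{k,T+s-k\}$, and hence $\Phi\geq\psi(2k-T)$.
\end{lemma}

\begin{proof}
We begin with a second moment estimate, as in \cite{BKT}. Let $U,V$ be nonempty sets of size at most $q$ in an extension field of $\F_q$, and let $\Xi$ be a subset of a dilate of $\F_q$. Put
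\[W=\{(\zeta,a,b,a',b')\in\Xi\times(U\times V)^2:a+\zeta b=a'+\zeta b'\}.\]
We claim that
\begin{equation}\label{moment}
|W|\leq|\Xi||U|^2|V|^2/q+4q|U||V|.
\end{equation}
After rescaling $V$ we may assume $\Xi\subseteq\F_q$. For an $\F_q$-linear functional $\ell$ on the span of $U\cup V$, let $R_U$ count the pairs $a,a'\in U$ with $\ell a=\ell a'$, and define $R_V$ likewise. The averages of $R_U/|U|$ and $R_V/|V|$ over $\ell$ are at most $2$, so we can fix $\ell$ with $R_UR_V\leq4|U||V|$. Let $n(\zeta)$ count the solutions of $\ell a+\zeta\ell b=\ell a'+\zeta\ell b'$. By Cauchy--Schwarz, $n(\zeta)\geq|U|^2|V|^2/q$ for every $\zeta\in\F_q$. Separating the cases $\ell b\neq\ell b'$ and $\ell b=\ell b'$ gives $\sum_{\zeta\in\F_q}n(\zeta)\leq|U|^2|V|^2+qR_UR_V$. Since $|W|\leq\sum_{\zeta\in\Xi}n(\zeta)$, the claim follows.

Now suppose $u<k$. Then $\delta(x/B)$ and $\delta(y/B)$ are less than $k$. Apply \eqref{moment}, in the factors of the ultraproduct, to $B$-definable sets $U\ni x$, $V\ni y$ and $\Xi\subseteq D$ containing $\xi$, with dimensions arbitrarily close to those of $x$, $y$ and $\xi$. By \eqref{collision} we get
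\[s+2T-u\leq\max\{s+2T-k,\ k+T\}.\]
As $u<k$, it follows that $s+2T-u\leq k+T$.
\end{proof}

\subsection{Fibring Lemma}

\begin{lemma}\label{fibring}
Let $x_1,y_1,x_2,y_2,\xi$ be independent over $B$, with $\xi\neq0$, and let $0\neq\lambda\in B$. Put
\[x_+=x_1+\lambda x_2,\qquad y_+=y_1+\lambda y_2,\qquad B_-=B\cup\{x_+,y_+\}.\]
Then the \emph{sum} $(x_+,y_+,\xi)$ is a configuration over $B$, the \emph{fibre} $(x_2,y_2,\xi)$ is a configuration over $B_-$, and $\xi\ind_BB_-$. Marking their invariants by $+$ and $-$, and those of $(x_i,y_i,\xi)$ over $B$ by $i$, we have
\[T_++T_-=T_1+T_2,\qquad \Phi_++\Phi_-\leq\Phi_1+\Phi_2.\]
\end{lemma}

\begin{proof}
The sum is a configuration because $(x_1,x_2)$, $(y_1,y_2)$ and $\xi$ are independent. Over $B_-$, the triple $(x_2,y_2,\xi)$ determines all five elements, so it has dimension $T_1+T_2+s-T_+$. On the other hand,
\[\delta(x_2/B_-)\leq\delta(x_2/Bx_+)=\delta(x_1,x_2/B)-\delta(x_+/B),\]
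the same holds for $y_2$, and $\delta(\xi/B_-)\leq s$. These three upper bounds add up to $T_1+T_2+s-T_+$, so all of them are equalities. This proves everything except the inequality for $\Phi$.

Let $v_i=x_i+\xi y_i$ and $v_+=v_1+\lambda v_2=x_++\xi y_+$. As $v_+\in\dcl(B_-\xi)$,
\[u_1+u_2\geq\delta(v_1,v_2/B\xi)=\delta(v_+/B\xi)+\delta(v_2/B\xi v_+)\geq u_++u_-.\qedhere\]
\end{proof}

\section{Definable Fields}

In this section we produce a subfield from configurations whose defect tends to zero. The first lemma combines the usual ratio set argument with an argument of Wagner \cite{Wag}, which is also used in \cite{HS}.

\begin{lemma}\label{invariant}
Let $K$ be a subfield invariant under all automorphisms fixing $C$, and suppose that $k=\sup_{a\in K}\delta(a/C)$ is positive and finite. Then $K$ is definable over $C$ and $\delta(K)=k$. Moreover, $K=\frac{Z-Z}{Z-Z}$ for every type-definable $Z\subseteq K$ with $\delta(Z)>k/2$.
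\end{lemma}

\begin{proof}
Let $Z$ be as stated and $\lambda\in K$. The image of $Z\times Z$ under $(z,z')\mapsto z+\lambda z'$ has dimension at most $k<2\delta(Z)$. So this map is not injective, and $\lambda\in\frac{Z-Z}{Z-Z}$. Taking for $Z$ a complete type over $C$, we see that $K$ is type-definable over $C$, of dimension $k$.

Choose a definable $W\supseteq K$ with $\delta(W)<2k$. By compactness there is a $C$-definable $W'\supseteq K$ with $W'+W'W'\subseteq W$. For $\lambda\in W'$ the same map sends $K\times K$ into $W$, so it is not injective and $\lambda\in K$. Thus $K=W'$.
\end{proof}

For the rest of the section, $\xi\in F$ satisfies $0<s=\delta(\xi/A)<\infty$.

\begin{definition}
An \emph{envelope} of $\xi$ over $A$ is a triple $(C,K,D)$, where $C\supseteq A$, $\xi\ind_AC$, $K$ is a $C$-definable subfield of finite dimension, and $D$ is a $C$-definable dilate of $K$ containing $\xi$. Its \emph{dimension} is $\delta(K)$. It is \emph{minimal} if no envelope of $\xi$ over $C$ has smaller dimension.
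\end{definition}

If an envelope exists, then so does a minimal one. Indeed, if $(C',K',D')$ is an envelope over $C$ with $\delta(K')<\delta(K)$, then $(C',K\cap K',D\cap D')$ is an envelope of dimension at most $\delta(K)/2$. All envelopes have dimension at least $s$, so this descent stops.

The next lemma is a form of dependent random choice \cite{Gow}.

\begin{lemma}\label{neighbours}
Let $v_1,v_2,\dots$ be tuples of finite dimension over $A$, with $v_n\ind_A\xi$ for each $n$. There is $C\supseteq A$ with $\xi\ind_AC$ and the following property. For every $n$ and every tuple $\bar\xi$ of realizations of $\tp(\xi/C)$, there is $v\ind_A\bar\xi$ such that $(v,\xi')\equiv_A(v_n,\xi)$ for every entry $\xi'$ of $\bar\xi$.
\end{lemma}

\begin{proof}
Choose $v^1,v^2,\dots$ successively, each realizing one of the types $\tp(v_n/A\xi)$ generically over the earlier choices, and using each $n$ infinitely often. Then $\xi,v^1,\dots,v^j$ are independent over $A$ for all $j$. So $C=A\cup\{v^j:j\geq1\}$ satisfies $\xi\ind_AC$.

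Given $n$ and $\bar\xi$, let $Z$ be the set of $v$ such that $(v,\xi')\equiv_A(v_n,\xi)$ for every entry $\xi'$. It is type-definable over $A\bar\xi$ and contains infinitely many independent $v^j$. Taking $r$ of them gives $r\delta(v_n/A)\leq\delta(\bar\xi/A)+r\delta(Z)$. Hence $\delta(Z)\geq\delta(v_n/A)$, and a generic element of $Z$ over $A\bar\xi$ works.
\end{proof}

\begin{proposition}\label{extraction}
Let $N_0,N>0$. Suppose that for every $\epsilon>0$ there are a tuple $b$ of finite dimension over $A$, with $\xi\ind_Ab$, and a configuration $(x,y,\xi)$ over $Ab$ with $\Phi\leq\epsilon$ and $N_0\leq T\leq2N$. Then $\xi$ has an envelope over $A$ of dimension at most $N$.
\end{proposition}

\begin{proof}
For each $n$ take such a configuration with $\Phi\leq1/n$. Lemma~\ref{array} gives $x_0,\dots,x_n,y_0,\dots,y_n$ which, together with $\xi$, are independent over $Ab$, and satisfy $(x_i,y_j,\xi)\equiv_{Ab}(x,y,\xi)$. Let $v_n$ consist of $b$ and all the $x_i,y_j$, and take $C$ from Lemma~\ref{neighbours}. Let $q=\tp(\xi/C)$, and let $K$ be the subfield generated by $q/q$.

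\medskip\noindent\textbf{Claim.} Every $\lambda\in K$ satisfies $\delta(\lambda/C)\leq N$.

\begin{proof}[Proof of the claim]
There is a sequence $\lambda_0=1,\lambda_1,\dots,\lambda_r$ in which each $\lambda_i$, $i\geq1$, is obtained from earlier terms by one of the rules
\begin{enumerate}
\item[(a)] $\lambda_i=(\xi'/\xi'')\lambda_j$, with $\xi',\xi''\models q$,
\item[(b)] $\lambda_i=-\lambda_j$, or $\lambda_i=-\lambda_j-\lambda_l$ with $j\neq l$,
\end{enumerate}
and such that $\lambda=\lambda_\mu/\lambda_\nu$ for two distinct indices $\mu,\nu$. Let $\bar\xi$ be a nonempty tuple from $q$ listing all realizations used. For large $n$, apply Lemma~\ref{neighbours} to $\bar\xi$, and denote the entries of the resulting tuple again by $b,x_i,y_j$. Put $B=Ab$, $m=\delta(x_0/B)$ and $m'=\delta(y_0/B)$. The $x_i,y_j$ are independent over $B\bar\xi$, with dimensions $m$ and $m'$. For every entry $\xi'$ of $\bar\xi$, each $(x_i,y_j,\xi')$ is a configuration over $B$ with the invariants $u,\Phi$ of the $n$-th configuration.

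To a step of kind (a) attach the two elements $x_i+\xi'y_i$ and $x_j+\xi''y_i$. Their joint dimension over $B\bar\xi$ is at most $2u=m+m'+\Phi$. To a step of kind (b) attach $x_i+x_j$ or $x_i+x_j+x_l$. Adding $\xi'y_0$ to this sum does not decrease its dimension over $B\xi'$, so by Lemma~\ref{calculus}(3) that dimension is at most $m'+3(u-m')\leq m+3\Phi$.

Let $L$ be the tuple of attached elements. Let $z$ consist of $x_0,\dots,x_r$ and the $y_i$ belonging to steps of kind (a). Adding up the bounds gives
\[\delta(z/B\bar\xi L)\geq m-3r\Phi,\]
which is positive for large $n$. Let $z'$ be a generic copy of $z$ over $B\bar\xi L$, with entries $x_i',y_i'$. Since $z$ and $z'$ give the same $L$, induction shows that $x_i'-x_i=\lambda_i(x_0'-x_0)$ for all $i\leq r$. The differences $y_i'-y_i$ are also determined by $x_0'-x_0$. Thus $z'\in\dcl(B\bar\xi zx_\nu')$, and so $\delta(x_\nu'/B\bar\xi z)\geq m-3r\Phi>0$. In particular $x_\nu'\neq x_\nu$, and $\lambda=(x_\mu'-x_\mu)/(x_\nu'-x_\nu)$. Therefore
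\[4m\geq\delta(\lambda,x_\mu,x_\nu,x_\nu'/B)\geq\delta(\lambda/B)+2m+(m-3r\Phi).\]
As $\bar\xi\ind_Ab$ and $m\leq N+\Phi$, we get
\[\delta(\lambda/C)\leq\delta(\lambda/A)=\delta(\lambda/B)\leq N+(3r+1)/n.\]
Now let $n\to\infty$.
\end{proof}

The ratio of two independent realizations of $q$ has dimension at least $s>0$. By Lemma~\ref{invariant}, $K$ is definable over $C$ and $\delta(K)\leq N$. The dilate $D=\xi K$ equals $\xi'K$ for every $\xi'\models q$. It is therefore invariant over $C$, and hence definable over $C$.
\end{proof}

A \emph{word} is a composition $f=f_n\circ\dots\circ f_1$ of maps of the forms $t\mapsto t-1$ and $t\mapsto\eta t$, in which $f_1$ is of the second form and the multipliers $\eta$ are independent realizations of $\tp(\xi/A)$.

\begin{lemma}\label{words}
If $\delta(f(1)/A)\leq N<\infty$ for every word $f$, then $\xi$ has an envelope over $A$ of dimension at most $N$.
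\end{lemma}

\begin{proof}
Write words as $f(t)=\rho t+y$, and let $m$ be the supremum of $\delta(y/A\rho)$ over all words. Since $f(1)=\rho+y$, we have $m\leq N$.

We check that $m>0$. Take $n>N/s$ independent multipliers $\eta_i$, with product $\rho$. Then $\delta(\rho/A)\leq N<ns$, so $(\eta_1,\dots,\eta_n)$ has positive dimension over $A\rho$. Hence so does $\eta_{i+1}\cdots\eta_n$ for some $1\leq i<n$. The word that multiplies by $\eta_1,\dots,\eta_n$ in turn, subtracting $1$ after the $i$-th multiplication, has linear part $\rho$ and $y=-\eta_{i+1}\cdots\eta_n$.

For $0<\epsilon<m/2$, choose words $f(t)=\rho t+y$ and $f'(t)=\rho't+y'$ that come within $\epsilon$ of the supremum, with $\xi$ and all their multipliers independent over $A$. Then
\[f(\xi f'(t))=\rho\xi\rho'\,t+(y+\xi\rho y')\]
is a word. So the configuration $(y,\rho y',\xi)$ over $A\rho\rho'$ has $u\leq m$ and $2m-2\epsilon\leq T\leq2m$. Its defect is at most $2\epsilon$, and Proposition~\ref{extraction} applies.
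\end{proof}

\section{Projection Theorem}

\begin{theorem}\label{projection}
Let $Y\subseteq F$ be type-definable over $A$, with $0<\delta(Y)<\infty$, and let $\xi\in F$ have $s=\delta(\xi/A)<\infty$. Put
\[e=\delta(Y+\xi Y)-\delta(Y),\qquad e_0=\min\{\delta(Y),s/3\}.\]
If $e<e_0$, then $\xi$ has an envelope over $A$ of dimension at most $\frac{e_0}{e_0-e}\,\delta(Y)$. For a coarse pseudo-finite dimension, it has one of dimension at most $\delta(Y+\xi Y)$.
\end{theorem}

\begin{proof}
For a configuration $(x,y,\xi)$ over $B$, let $E$ be the average of the defects of $(x,y,\xi)$ and $(y,x,\xi)$. Thus
\[T+E=\delta(x+\xi y/B\xi)+\delta(y+\xi x/B\xi).\]
We have $\Phi\leq2E$, and the lower bounds of Lemmas~\ref{kaufman} and~\ref{falconer} for $\Phi$ also hold for $E$.

\medskip\noindent\textbf{Claim A.} Every configuration has two \emph{successors}, with the same $\xi$ and $s$, such that $T_\pm=T\pm E$ and $E_++E_-\leq2E$. Their parameter sets extend $B$ by tuples of finite dimension.

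\begin{proof}[Proof of Claim A]
Lemma~\ref{array} gives independent $x_0,x_1,y_0,y_1,\xi,\lambda$ such that all the triples $(x_i,y_j,\xi)$ and $(x_i,y_j,\lambda)$ have the type of $(x,y,\xi)$ over $B$. Apply Lemma~\ref{fibring} over $B\lambda$ to the pairs $(x_0,y_0)$ and $(y_1,x_1)$, and let the successors be the sum and the fibre. Here $x_+=x_0+\lambda y_1$ and $y_+=y_0+\lambda x_1$. So $T_+=T+E$, and hence $T_-=T-E$. The lemma also gives $\Phi_++\Phi_-\leq2E$. Applied to $(y_0,x_0)$ and $(x_1,y_1)$, it gives the same bound for the two successors with their first two entries interchanged. Now average the two bounds.
\end{proof}

Start with two independent generic elements of $Y$ over $A\xi$. This configuration has $T_0=2\delta(Y)$ and $E_0\leq2e$. Fix $\theta\in(2e,2e_0)$ and $r\in(0,1)$, and put $T^*=T_0\bigl(\theta/(\theta-2e)\bigr)^{1/r}$.

\medskip\noindent\textbf{Claim B.} There is a sequence of configurations starting from this one, each a successor of the one before, with $E_n\leq\theta<T_n\leq T^*$ and $E_n\to0$.

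\begin{proof}[Proof of Claim B]
Let $\Psi=E+\kappa T^r$, where $\kappa=(\theta-2e)/T_0^r$. Then $\Psi_0\leq\theta<T_0$. Suppose that $\Psi_n\leq\theta<T_n$, so that $E_n\leq\theta$ and $T_n\leq T^*$. From $\psi(T_n)\leq E_n\leq\theta$ we get $T_n\geq2s-\theta>2\theta$. Hence both successors have $T>\theta$. Choose the one with the smaller value of $\Psi$. By Claim A and Taylor's theorem,
\[\Psi_{n+1}\leq E_n+\kappa\,\frac{(T_n+E_n)^r+(T_n-E_n)^r}{2}\leq\Psi_n-\kappa'E_n^2,\]
where $\kappa'>0$ depends only on $\kappa$, $r$ and $T^*$. So the induction continues, and $\sum E_n^2<\infty$.
\end{proof}

By Proposition~\ref{extraction}, $\xi$ has an envelope. Let $(C,K,D)$ be a minimal one, with $k=\delta(K)$, and repeat the construction over $C$. Minimality gives $k\leq T^*/2$. Letting $\theta\to2e_0$ and $r\to1$ proves the first bound.

Finally, let $\delta$ be a coarse pseudo-finite dimension, and suppose $k>\delta(Y)+e$. We can then choose $\theta$ so that also $2k-T_0>\theta$. If $2k-T_n>\theta$, then $\psi(2k-T_n)\leq E_n\leq\theta$ gives $2k-T_n>2\theta$, and so $2k-T_{n+1}>\theta$. Thus $T_n<2k-\theta$ for all $n$. Proposition~\ref{extraction} now yields an envelope over $C$ of dimension at most $k-\theta/2$, contradicting minimality.
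\end{proof}

\begin{corollary}\label{yyy}
Let $Y$ be type-definable over $A$, with $0<\delta(Y)<\infty$ and $\delta(YY-Y)\leq(1+\gamma)\delta(Y)$, where $\gamma<1/3$. Then $Y$ generates an $A$-definable subfield of dimension at most $\delta(Y)/(1-3\gamma)$. If $\gamma<1/6$, or if $\delta$ is a coarse pseudo-finite dimension, this subfield is $\frac{Y-Y}{Y-Y}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{projection} to $\xi=-a$, where $a$ is generic in $Y$ over $A$. We get an envelope $(C,K,D)$ within the stated bound, and with $\delta(K)<2\delta(Y)$ in the last two cases. As $a\in D$ is generic in $Y$ over $C$, we have $\delta(Y\cap D)=\delta(Y)$. For $t\notin K$ the map $(z,z')\mapsto tz-z'$ is injective on $D\times D$. Since $\delta(YY-Y)<2\delta(Y)$, it follows that $Y\subseteq K$. Now apply Lemma~\ref{invariant} to the subfield generated by $Y$.
\end{proof}

\section{Main Theorem}

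\begin{theorem}\label{main}
Let $X\subseteq F$ be type-definable over $A$, with $0<\delta(X)<\infty$. Suppose that $\delta(X+X)\leq(1+\alpha)\delta(X)$ and $\delta(XX)\leq(1+\beta)\delta(X)$, where
\begin{equation}\label{hypothesis}
5\alpha+\beta+\max\{\alpha,\beta\}<1.
\end{equation}
Let $p$ be a generic type on $X$ over $A$, let $c\models p$, and let $K$ be the subfield generated by $p/p$. Then $K$ and $cK$ are definable over $A$ and do not depend on $p$ or $c$. They satisfy
\[\delta(X)\leq\delta(K)<\infty,\qquad \delta(X\setminus cK)\leq(\alpha+\beta)\delta(X).\]
Moreover, the following hold.
\begin{enumerate}
\item If $6\alpha+2\beta<1$, then $\delta(K)\leq\frac{1+\beta}{1-6\alpha-2\beta}\,\delta(X)$.
\item If $\delta$ is a coarse pseudo-finite dimension, then $\delta(K)$ is at most $(1+2\alpha+\beta)\delta(X)$.
\item If $\delta(K)<2\delta(X)$, which holds in case (2) and whenever $12\alpha+5\beta<1$, then $K=\frac{p-p}{p-p}$.
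\end{enumerate}
\end{theorem}

We rescale $\delta$ so that $\delta(X)=1$. The proof has three steps. We find a ratio $\xi$ for which $X+\xi X$ is small, we show that $\xi$ has an envelope, and we transfer the envelope to $X$. The first step uses popular ratios, in the manner of Elekes and Ruzsa \cite{ER}.

\begin{lemma}\label{ratio}
There are $a,b\in X$, each generic over $A$, and $\tau\in[0,\beta]$, such that $\xi=-a/b$ satisfies
\[\delta(b/A\xi)=1-\tau,\qquad \delta(\xi/A)\geq1-\beta+2\tau,\qquad \delta(X+\xi X)\leq1+2\alpha+\tau.\]
\end{lemma}

\begin{proof}
Let $a_1,b_2$ be independent generic elements of $X$, with product $\pi$. Let $(a_2,b_1)$ be a generic copy of $(a_1,b_2)$ over $A\pi$. The four elements have joint dimension $4-\delta(\pi/A)\geq3-\beta$. Put $\xi=-a_1/b_1=-a_2/b_2$ and $r_i=\delta(b_i/A\xi)$. Then
\[\delta(\xi/A)+r_1+r_2\geq3-\beta,\qquad \delta(\xi/A)+r_i=\delta(a_i,b_i/A)\leq2.\]
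Hence $r_1,r_2\geq1-\beta$. Let $(a,b)$ be a pair $(a_i,b_i)$ with the larger $r_i$, and let $\tau=1-r_i$. This gives the first two assertions.

Let $x,y\in X$. Replacing them by conjugates over $A\xi$, we may assume $b\ind_{A\xi}(x,y)$. Since $x+\xi y=(x+a)+\xi(y+b)$, Lemma~\ref{calculus}(2), with $v=(x,y)$, $v'=(x+a,y+b)$ and $z=b$, gives $\delta(x+\xi y/A\xi)\leq2(1+\alpha)-(1-\tau)$.
\end{proof}

Fix such $a,b,\xi,\tau$, and put
\[s=\delta(\xi/A),\qquad e=2\alpha+\tau,\qquad g=\alpha+\max\{\alpha,\tau\}.\]
By \eqref{hypothesis},
\begin{equation}\label{window}
s-2e\geq1-\beta-4\alpha>g.
\end{equation}

In the proof of Theorem~\ref{projection}, the dimension of the fibre moved in steps controlled by $e$. We now arrange steps controlled by $g$. Let $B\supseteq A$, let $w\in F$ have finite dimension over $B$, and let $\lambda\neq0$ satisfy $w\ind_B\lambda$. Define
\[h_w(\lambda)=\max\{\delta(w+\lambda x/B\lambda):x\text{ is generic in }X\text{ over }B\lambda w\}.\]
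The maximum exists by compactness, since a lower bound on $\delta(x/B\lambda w)$ or on $\delta(w+\lambda x/B\lambda)$ says that a certain family of definable sets is avoided.

\begin{lemma}\label{steps}
Let $B,w,\lambda$ be as above.
\begin{enumerate}
\item If $\eta\equiv_A\xi$ and $\eta\ind_AB\lambda w$, then $h_w(\lambda\eta^{\pm1})\leq h_w(\lambda)+\alpha+\tau$.
\item If $h_w(1)\leq\delta(w/B)+\alpha$ and $\lambda\neq1$, then $h_w(\lambda-1)\leq h_w(\lambda)+2\alpha$.
\item If $w\in X$ and $\lambda\neq1$, then $h_w(1/(\lambda-1))\leq h_w(1/\lambda)+2\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mu=\lambda\eta$ and $B'=B\cup\{\lambda,\eta\}$. Choose $x$ attaining $h_w(\mu)$ and generic over $B'w$. By Lemma~\ref{calculus}(1), $\delta(w+\mu x/B')=h_w(\mu)$. Choose $(a',b')$ with $(a',b',\eta)\equiv_A(a,b,\xi)$ and $(a',b')\ind_{A\eta}B'wx$. Since $\eta\ind_AB\lambda w$, additivity gives $(a',b')\ind_AB\lambda w$. So $a'$ is generic in $X$ over $B\lambda w$, and
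\[\delta(w+\lambda a'/B')\leq\delta(w+\lambda a'/B\lambda)\leq h_w(\lambda).\]
Now $w+\mu x=(w+\lambda a')+\mu(x+b')$. Apply Lemma~\ref{calculus}(2) over $B'$, with $v=(w,x)$, $v'=(w+\lambda a',x+b')$ and $z=b'$. It gives
\[h_w(\mu)\leq h_w(\lambda)+(1+\alpha)-(1-\tau).\]
For $\eta^{-1}$, interchange $a'$ and $b'$.

(2) We work over $B\lambda$. Let $x$ attain $h_w(\lambda-1)$, and let $x'$ be generic in $X$ over $B\lambda wx$. We have $w+(\lambda-1)x=(w+\lambda x+x')-(x+x')$. Parts (2) and (3) of Lemma~\ref{calculus} give
\begin{align*}
h_w(\lambda-1)&\leq\delta(w+\lambda x+x')+(1+\alpha)-1\\
&\leq\delta(w+\lambda x)+\delta(w+x')-\delta(w)+\alpha\leq h_w(\lambda)+2\alpha.
\end{align*}

(3) Let $x$ attain $h_w(1/(\lambda-1))$, and take $x'$ as before. We have $x+(\lambda-1)w=(x+\lambda w+x')-(w+x')$, and $w+x'\in X+X$. In the same way,
\begin{align*}
h_w(1/(\lambda-1))&\leq\delta(x+\lambda w+x')+(1+\alpha)-1\\
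&\leq\delta(x+\lambda w)+\delta(x+x')-1+\alpha\leq h_w(1/\lambda)+2\alpha.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{envelope}
The element $\xi$ has an envelope over $A$. For a coarse pseudo-finite dimension, it has one of dimension at most $1+e$.
\end{proposition}

\begin{proof}
Suppose not. If there is no envelope, put $k=\infty$. Otherwise $\delta$ is a coarse pseudo-finite dimension, and a minimal envelope $(C,K,D)$ has dimension $k>1+e$. In that case choose $(a,b)\ind_{A\xi}C$ and replace $A$ by $C$; the conclusions of Lemma~\ref{ratio} are preserved. In both cases, no envelope over $A$ has dimension less than $k$.

Call a configuration $(w,w',\xi)$ over $B\supseteq A$ \emph{good} if
\[\delta(\xi/B)=s,\qquad \Phi\leq2e,\qquad 2e<T<2k-2e,\]
and one of the following holds:
\begin{enumerate}
\item[(I)] $h_w(1)\leq\delta(w/B)+\alpha$ and $h_{w'}(1)\leq\delta(w'/B)+\alpha$;
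\item[(II)] $w,w'\in X$.
\end{enumerate}
Two independent generic elements of $X$ over $A\xi$ give a good configuration with $T=2$. By Lemmas~\ref{kaufman} and~\ref{falconer}, every good configuration has $T\geq2s-2e$ and $2k-T\geq2s-2e$; the second inequality is trivial when $k=\infty$. Applying this also to the configuration with $T=2$, and using \eqref{window}, we get
\begin{equation}\label{room}
\min\{T,\ 2k-T,\ 2,\ 2k-2\}\geq2s-2e>s+g.
\end{equation}
We show that from any good configuration one obtains another whose defect is smaller by at least $s-2e-g>0$. This is a contradiction, since defects are non-negative.

Fix a good configuration and one of the cases (I), (II) that holds for it. For $\lambda\neq0$ with $\lambda\ind_B(w,w',\xi)$, put
\[S(\lambda)=h_w(\lambda)+h_{w'}(\lambda),\qquad t(\lambda)=\min\{T+2,2k\}-S(\lambda).\]

\medskip\noindent\textbf{Claim.} There is such a $\lambda$ with $s-g\leq t(\lambda)\leq s+g$.

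\begin{proof}[Proof of the claim]
We have $S(1)\leq T+2\alpha$ in case (I), and $S(1)\leq2+2\alpha$ in case (II). As $2\alpha\leq g$, \eqref{room} gives $t(1)\geq s$.

By Lemma~\ref{words} there is a word $f=f_n\circ\dots\circ f_1$ for which $d=\delta(f(1)/A)$ satisfies $d>T+1$ if $k=\infty$, and $d>k-s/2$ if $k<\infty$. Choose its tuple of multipliers independent from $Bww'\xi$ over $A$. Let $\nu_0=1$ and $\nu_i=f_i(\nu_{i-1})$. For $i\geq1$ the element $\nu_i$ has positive dimension, so it is neither $0$ nor $1$. Put $\lambda_i=\nu_i$ in case (I), and $\lambda_i=1/\nu_i$ in case (II). By Lemma~\ref{steps},
\[t(\lambda_i)\geq t(\lambda_{i-1})-2g.\]

Lemma~\ref{kaufman}, applied to $(w,x,\lambda_n)$ with $x$ generic in $X$, gives $h_w(\lambda_n)\geq\min\{\delta(w/B)+1,d\}$, and likewise for $w'$. Both $\delta(w/B)$ and $\delta(w'/B)$ are at least $T/2-e$, because $\Phi\leq2e$. So $S(\lambda_n)\geq\min\{T+2-2e,2d\}$, and therefore $t(\lambda_n)\leq s$. The first $\lambda_i$ with $t(\lambda_i)\leq s+g$ is as required.
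\end{proof}

Fix this $\lambda$ and write $t=t(\lambda)$. Then $\psi(t)\geq s-g$ and $t>2e$. Choose $x,x'\in X$ attaining $h_w(\lambda)$ and $h_{w'}(\lambda)$. Moving $x$ over $B\lambda w$, and then $x'$ over $B\lambda w'$, we may assume that $w,w',x,x',\xi$ are independent over $B\lambda$. By Lemma~\ref{ratio}, the configuration $(x,x',\xi)$ has defect at most $2e$. Lemma~\ref{fibring}, applied over $B\lambda$ to $(w,w')$ and $(x,x')$, gives
\[T_+=S(\lambda),\qquad T_-=T+2-S(\lambda),\qquad \Phi_++\Phi_-\leq\Phi+2e.\]

Suppose first that $T+2\leq2k$. Then $T_-=t$, so $\Phi_-\geq s-g$ by Lemma~\ref{kaufman}. Hence $\Phi_+\leq\Phi-(s-2e-g)$. Also $T_+\geq T>2e$ and $2k-T_+\geq t>2e$. Divide the sum by $\lambda$, which does not change its invariants. We obtain the configuration $(w/\lambda+x,\ w'/\lambda+x',\ \xi)$ over $B\lambda$. For $x''\in X$ generic over $B\lambda wx$, Lemma~\ref{calculus}(3) gives, over $B\lambda$,
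\[\delta(w/\lambda+x+x'')\leq\delta(w/\lambda+x)+\delta(x+x'')-1\leq\delta(w/\lambda+x)+\alpha.\]
Every element of $X$ generic over $B\lambda$ and $w/\lambda+x$ is conjugate over these to such an $x''$. The same applies to the second entry. So the new configuration satisfies (I) and is good.

Suppose now that $T+2>2k$. Then $k$ is finite and $2k-T_+=t$, so $\Phi_+\geq s-g$ by Lemma~\ref{falconer}. Hence $\Phi_-\leq\Phi-(s-2e-g)$. Also $2e<t<T_-\leq2<2k-2e$. The fibre satisfies (II), so it is good.
\end{proof}

\begin{lemma}\label{exceptional}
Let $D$ be a dilate of a subfield $K$ of any field. The map $(z,y,y')\mapsto(z+y,zy')$ is injective on the triples with $z\notin D$, $y\in D$ and $y'\in D\setminus\{0\}$. In particular, if $D\subseteq F$ is definable and $\delta(X\cap D)=1$, then $\delta(X\setminus D)\leq\alpha+\beta$.
\end{lemma}

\begin{proof}
Suppose that $z+y=z_1+y_1$ and $zy'=z_1y_1'$. Then $z_1=\kappa z$ with $\kappa\in K$, and $(1-\kappa)z=y_1-y\in D$. As $z\notin D$, we get $\kappa=1$, and the two triples coincide. Restricting the map to elements of $X$ gives $\delta(X\setminus D)+2\leq\delta(X+X)+\delta(XX)$.
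\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Call a definable subfield $K'$ of finite dimension \emph{large} if it has a dilate $D'$ with $\delta(X\cap D')=1$.

We first show that the field $K'$ of any envelope $(C,K',D_0)$ of $\xi$ is large. We may assume $(a,b)\ind_{A\xi}C$, and then $(a,b)\ind_AC$. The dilate $aK'=bD_0$ is definable over $Cb$, so
\[\delta(X\cap aK')\geq\delta(a/Cb)=\delta(a,b/A)-1=s-\tau\geq1-\beta.\]
For distinct dilates $D_1,D_2$ of $K'$, addition is injective on $D_1\times D_2$. Hence
\[\delta(X\cap D_1)+\delta(X\cap D_2)\leq1+\alpha<2(1-\beta).\]
So $aK'$ is the only dilate of $K'$ that meets $X$ in dimension at least $1-\beta$. It is therefore invariant over $C$ and contains $\tp(a/C)$, which has dimension $1$.

By Proposition~\ref{envelope} large fields exist, and all have dimension at least $1$. Choose one, $K_0$, of dimension less than twice the infimum, and a dilate $D$ with $\delta(X\cap D)=1$. Let $K'$ be any large field, with dilate $D'$. By Lemma~\ref{exceptional}, $\delta(X\setminus D')\leq\alpha+\beta<1$, so $\delta(X\cap D\cap D')=1$. As $D\cap D'$ is a dilate of $K_0\cap K'$, this field is large. By the choice of $K_0$ it is not a proper subfield of $K_0$. Thus $K_0\subseteq K'$ and $D\subseteq D'$. It follows that $K_0$ and $D$ are invariant over $A$, and hence definable over $A$.

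Since $\delta(X\setminus D)\leq\alpha+\beta<1$, every generic type $p$ on $X$ over $A$ lies in $D$. So $D=cK_0$ and $K\subseteq K_0$. By Lemma~\ref{invariant} the field $K$ is definable, and it is large because $p\subseteq cK$. Hence $K=K_0$, which proves the main assertions.

We have also shown that $\delta(K)$ is at most the dimension of any envelope of $\xi$. So (2) follows from Proposition~\ref{envelope}. If $6\alpha+2\beta<1$, then $3e<s\leq2$, and Theorem~\ref{projection} with $Y=X$ gives
\[\delta(K)\leq\frac{s}{s-3e}\leq\frac{1-\beta+2\tau}{1-\beta-6\alpha-\tau}\leq\frac{1+\beta}{1-6\alpha-2\beta}.\]
This is (1). Finally, (3) is Lemma~\ref{invariant} with $Z=c^{-1}p$.
\end{proof}

We now pass to finite sets.

\begin{corollary}\label{maincor}
For every $\epsilon>0$ there is $N$ such that the following holds. If $A$ is a finite subset of a field, $|A|\geq N$, and
\[|A+A|^5\,|AA|\,\max\{|A+A|,|AA|\}\leq|A|^{8-\epsilon},\]
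then there are a finite subfield $K$ and an element $c\neq0$ with
\[|K|\leq 2\,\frac{|A+A||AA|}{|A|},\qquad |A\setminus cK|\leq 2\,\frac{|A+A||AA|}{|A|^2}.\]
\end{corollary}

\begin{proof}
Suppose that there are counterexamples $A_n\subseteq F_n$ with $|A_n|\to\infty$. Let $X$ be their ultraproduct, with the dimension of Example~\ref{pf} for $N_n=|A_n|$. Then $\alpha=\delta(X+X)-1$ and $\beta=\delta(XX)-1$ satisfy \eqref{hypothesis}. By Theorem~\ref{main} and \L o\'s's theorem, for $\mathcal U$-almost all $n$ there are a subfield $K_n$ of size $q$ and an element $c_n\neq0$ with
\[q\leq|A_n|^{1+2\alpha+\beta+o(1)},\qquad |A_n\setminus c_nK_n|=o(|A_n|).\]
Here limits are taken along $\mathcal U$. We drop the index $n$. Put $A'=c^{-1}A\cap K^\times$, $r=|A'|=(1-o(1))|A|$ and $M=|A+A||AA|$. The injection in Lemma~\ref{exceptional} gives $|A\setminus cK|\,r^2\leq M$, which implies the second bound.

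For the first bound we use the estimate of Garaev \cite{Gar}, by way of Vinh's incidence argument \cite{Vinh}. Let $P=(A'+A')\times A'A'\subseteq K^2$, so that $|P|\leq M$. Summing over the non-vertical lines $\ell$ of $K^2$, we have $\sum|\ell\cap P|=q|P|$ and $\sum|\ell\cap P|^2\leq q|P|+|P|^2$. Hence
\[\sum_\ell\bigl(|\ell\cap P|-|P|/q\bigr)^2\leq qM.\]
Each of the $r^2$ lines $y=a(x-b)$ with $a,b\in A'$ contains at least $r$ points of $P$. If $M/q\leq2r/3$, it follows that
\[r^4/9\leq qM\leq|A|^{3+3\alpha+2\beta+o(1)}.\]
This is impossible, since $3\alpha+2\beta<1$. So $q<3M/(2r)\leq2M/|A|$, and $A$ is not a counterexample.
\end{proof}

\begin{corollary}\label{finiteprojection}
For every $\epsilon>0$ there is $N$ such that the following holds. Let $A$ and $\Xi\neq\emptyset$ be finite subsets of a field, with $|A|\geq N$ and
\[M=\max_{\xi\in\Xi}|A+\xi A|\leq|A|^{1-\epsilon}\min\{|A|,|\Xi|^{1/3}\}.\]
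Then there are a subfield $K$ with $|K|\leq|A|^\epsilon M$, and an element $c\neq0$, such that $|\Xi\cap cK|\geq|A|^{-\epsilon}|\Xi|$.
\end{corollary}

\begin{proof}
Since $M<|A|^2$, we have $\Xi\subseteq\frac{A-A}{A-A}$, and so $|\Xi|\leq|A|^4$. Take an ultraproduct of counterexamples as before, and apply Theorem~\ref{projection} to the ultraproduct of the sets $A$ and a generic element of the ultraproduct $\boldsymbol\Xi$ of the sets $\Xi$. The resulting envelope $(C,K,D)$ has $\delta(\boldsymbol\Xi\cap D)=\delta(\boldsymbol\Xi)$ and $\delta(K)\leq\lim_{\mathcal U}\log M/\log|A|$. By \L o\'s's theorem, almost all of the sets are not counterexamples.
\end{proof}

\begin{example}\label{sharp}
Let $p$ run through the primes.
\begin{enumerate}
\item Let $A=\F_p+\F_pt\subseteq\F_p(t)$. Then $|A+A|=|A|=p^2$ and $|AA|\leq p^3$, while the only finite subfield of $\F_p(t)$ is $\F_p$. So Corollary~\ref{maincor} fails for $\epsilon=0$. Passing to the ultraproduct, Theorem~\ref{main} fails for $\alpha=0$, $\beta=1/2$, and hence also for $\alpha=\beta=1/2$.

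\item With the same $A$, let $\Xi$ be the set of the $p^3-p$ rational functions of degree one. Then $|A+\xi A|\leq p^3$ for all $\xi\in\Xi$. In the ultraproduct, with $N_p=p$, a generic $\xi$ has $s=3$, $e\leq1$ and no envelope. So the constant $1/3$ in Theorem~\ref{projection} is optimal.

\item Let $U,V\subseteq\F_p^\times$ be nonempty, of size at most $p^{1/8}$, and let $A=\F_p\cup\{u(t+v):u\in U,\ v\in V\}$. Then $|A+A|\leq3p|U|$, $|AA|\leq3p|V|$ and $|A\setminus\F_p|=|U||V|$. So the bound on $|A\setminus cK|$ in Corollary~\ref{maincor} is optimal up to a constant factor.

\item Following Garaev \cite{Gar}, intersect a geometric progression of length $L\approx p^{0.95}$ in $\F_p$ with a suitable interval of length $L$. This gives a set $A$ with $|A|\geq L^2/p$ and $|A+A|,|AA|\leq2L$. So the bound on $|K|$ is optimal up to a constant factor.
\end{enumerate}
\end{example}

We do not know whether part (2) of Theorem~\ref{main} holds for every continuous real dimension. The only place where counting enters its proof is Lemma~\ref{falconer}.

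\begin{thebibliography}{99}

\bibitem{BSZ} C. Bachoc, O. Serra and G. Z\'emor, \emph{Revisiting Kneser's theorem for field extensions}, Combinatorica 38 (2018), 759--777.

\bibitem{BB} M. Bays and E. Breuillard, \emph{Projective geometries arising from Elekes--Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 627--681.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BG} J. Bourgain and A. Glibichuk, \emph{Exponential sum estimates over a subgroup in an arbitrary finite field}, J. Anal. Math. 115 (2011), 51--70.

\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. 14 (2004), 27--57.

\bibitem{CCS} A. Cochrane, T. Cochrane and C. Spencer, \emph{Stepanov's method and uniform sumset estimates in arbitrary finite fields}, arXiv:2611.28533.

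\bibitem{ER} G. Elekes and I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. 40 (2003), 301--308.

\bibitem{ES} P. Erd\H{o}s and E. Szemer\'edi, \emph{On sums and products of integers}, in Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.

\bibitem{Fal} K. J. Falconer, \emph{Hausdorff dimension and the exceptional set of projections}, Mathematika 29 (1982), 109--115.

\bibitem{Gar} M. Z. Garaev, \emph{The sum-product estimate for large subsets of prime fields}, Proc. Amer. Math. Soc. 136 (2008), 2735--2739.

\bibitem{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem for arithmetic progressions of length four}, Geom. Funct. Anal. 8 (1998), 529--551.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025), 515--549.

\bibitem{Ham} Y. O. Hamidoune, \emph{An isoperimetric method in additive theory}, J. Algebra 179 (1996), 622--630.

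\bibitem{HS} Y. He and S. Starchenko, \emph{Sum-product phenomenon via dimension}, arXiv:2607.03384.

\bibitem{Hru} E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013), 463--495.

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem{Kau} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968), 153--155.

\bibitem{KM} K. Krupi\'nski and S. Machado, \emph{On the structure of approximate rings}, arXiv:2604.04581.

\bibitem{Lewko} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{LRN} L. Li and O. Roche-Newton, \emph{An improved sum-product estimate for general finite fields}, SIAM J. Discrete Math. 25 (2011), 1285--1296.

\bibitem{MP} B. Murphy and G. Petridis, \emph{Products of differences over arbitrary finite fields}, Discrete Analysis 2018:18.

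\bibitem{Tao} T. Tao, \emph{The sum-product phenomenon in arbitrary rings}, Contrib. Discrete Math. 4 (2009), 59--82.

\bibitem{Vinh} L. A. Vinh, \emph{The Szemer\'edi--Trotter type theorem and the sum-product estimate in finite fields}, European J. Combin. 32 (2011), 1177--1181.

\bibitem{Wag} F. O. Wagner, \emph{Dimensional groups and fields}, J. Symb. Log. 85 (2020), 918--936.

\end{thebibliography}

\end{document}
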